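\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\N{\mathbb N}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\z{\mathcal Z}
\def\pp{\mathcal P}
\def\bm{\mathbf m}
\def\bp{\mathbf p}
\def\ve{\varepsilon}
\def\rd{\mathrm d}
\def\wh{\widehat}
\def\wt{\widetilde}
\def\one{\mathbf 1}
\def\Vol{\mathrm{Vol}}
\def\diam{\operatorname{diam}}

\title{Volumes of balls in the Brownian plane\\
and the Hausdorff measure of the Brownian sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Curien and Le Gall determined the law of the boundary lengths and volumes of
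hulls in the Brownian plane, and asked for a similar formula for balls. We
obtain the joint law of all three processes. The Laplace transform of the
volume of the unit ball is expressed through a hypergeometric function, and
the probability that this volume exceeds $v$ is asymptotic to
$6\sqrt v\,e^{-\theta_*v}$, where $\theta_*=3\Gamma(1/4)^8/(512\pi^2)$.
We then show that, at small scales in the Brownian sphere, arbitrary sets of
a given diameter have the same upper density as balls. This identifies the
constant in a theorem of Le Gall: the Hausdorff measure of the Brownian sphere
with gauge $r^4\log\log(1/r)$ is exactly $3\Gamma(1/4)^8/(32\pi^2)$ times its
volume measure.
\end{abstract}

\section{Introduction}

The Brownian sphere, or Brownian map, is the scaling limit of large random
quadrangulations \cite{LGU,Mie2}, and the Brownian plane is its scale invariant,
infinite-volume counterpart. Exact distributions in these spaces are mostly
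known for hulls, that is, for balls whose holes have been filled in. The present
work deals with the balls themselves. We compute the law of their volume, and
we use it to find the exact relation between the volume measure and the metric.

Let $(\pp_\infty,D_\infty)$ be the Brownian plane with root $\rho_\infty$,
and let $|A|$ denote the volume of $A\subset\pp_\infty$. We write $B_r$ for the
closed ball of radius $r$ around $\rho_\infty$. The hull $B^\bullet_r$ is the
union of $B_r$ and of the bounded components of its complement, and $Z_r$ is
the boundary length of $B_r^\bullet$ defined in \cite{CL}. The variable $Z_r$
has the Gamma distribution with parameter $3/2$ and mean $r^2$. The main
results of Curien and Le Gall \cite[Theorems 1.3 and 1.4]{CL} give the law of
$(Z_r,|B_r^\bullet|)_{r>0}$ and the Laplace transform of $|B_r^\bullet|$ given
$Z_r$. They left the case of $|B_r|$ open, apart from the formula
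$\E[|B_r|]=2r^4/21$.

Our first theorem determines the law of $(Z_r,|B^\bullet_r|,|B_r|)_{r>0}$.
Fix $0=r_0<r_1<\dots<r_n$, reals $\lambda_1,\dots,\lambda_n\ge0$, and
nonnegative step functions $f_1,\dots,f_n$ on $[0,\infty)$ with finitely many
steps. With $B^\bullet_0=\varnothing$, and with $\rd x$ denoting volume, set
$$A=\sum_{j=1}^n\Big(\lambda_jZ_{r_j}
+\int_{B^\bullet_{r_j}\setminus B^\bullet_{r_{j-1}}}
f_j(D_\infty(\rho_\infty,x))\,\rd x\Big).$$
Every nonnegative linear combination of boundary lengths, hull volumes and
ball volumes is of this form.

\begin{theorem}\label{joint}
For $1\le j\le n$, let $u_j,g_j$ be the positive $C^1$ solutions on
$(r_{j-1},\infty)$, bounded near $\infty$, of
$$u_j''=4u_j^2-2f_j,\qquad g_j''=8u_jg_j,$$
specified as follows: $u_1$ is the smallest one with $u_1(0+)=\infty$,
$x^3g_1(x)\to1$ as $x\to0$, and
$$u_{j+1}(r_j)=u_j(r_j)+\lambda_j,\qquad g_{j+1}(r_j)=g_j(r_j).$$
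Then
$$\E[e^{-A}]=\Big(\frac{3}{2(u_n(r_n)+\lambda_n)}\Big)^{3/2}g_n(r_n).$$
\end{theorem}

When the $f_j$ are constant, this is a Laplace transform version of the law
described in \cite[Theorem 1.3]{CL}. For a single radius we can eliminate the
differential equations.

\begin{theorem}\label{explicit}
Let $r>0$, $\mu,\nu\ge0$ and $a=\sqrt{\nu/2}$. Set
$$J(p)=\int_0^\infty\frac{\rd y}{\sqrt{\frac83(p+y-a)^2(p+y+2a)-4\mu y}}$$
for those $p>a$ such that the radicand is positive on $[0,\infty)$. There is a
unique $p$ with $J(p)=r$, and for every $\ell>0$,
$$\E\Big[e^{-\mu|B_r|-\nu|B^\bullet_r|}\,\Big|\,Z_r=\ell\Big]
=\frac{r^3}{3|J'(p)|}\,\exp\Big(-\ell\Big(p-\frac3{2r^2}\Big)\Big).$$
\end{theorem}

The case $\mu=0$ is \cite[Theorem 1.4]{CL}. The case $\nu=0$ answers the
question asked after that theorem.

\begin{corollary}\label{hyper}
Let $F(t)={}_3F_2(\frac14,\frac34,1;\frac56,\frac76;t)$. For $\mu\ge0$,
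$$\E[e^{-\mu|B_r|}]=\frac1{F(t)+4tF'(t)},\qquad
\text{where $t\in[0,1)$ solves }\ \tfrac{81}8\,tF(t)^4=\mu r^4.$$
For every integer $n\ge1$,
$\E[|B_1|^n]=n!\,(-\frac8{81})^n\,[t^n]F(t)^{-4n-1}$.
\end{corollary}

The first two moments are $2/21$ and $1472/105105$. Although the Laplace
transform is given in parametric form, it yields a simple equivalent for the
tail. Set
$$\theta_*=\frac{3\,\Gamma(1/4)^8}{512\,\pi^2}\approx17.73.$$

\begin{theorem}\label{tail}
As $v\to\infty$, we have $\P(|B_1|>v)\sim6\sqrt v\,e^{-\theta_*v}$.
\end{theorem}

Let us compare these statements with the work that followed \cite{CL}.
Hull volumes in discrete models were studied by M\'enard \cite{Men} and Guitter
\cite{Gui}. The holes of balls are described by growth-fragmentations
\cite{BCK} and by Brownian disks \cite{LGD}. Le Gall \cite{LGA} proved that the
first two derivatives of $r\mapsto|B_r|$ form a Markov process solving an explicit
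stochastic differential equation. To our knowledge, no formula for the law of
$|B_r|$ was available. The best tail estimate we know of comes from the moment
bounds of \cite{LGH}, which give exponential decay at an unspecified rate.

Our last result concerns the Brownian sphere $(\bm_\infty,D,\Vol)$ of volume
$1$, with closed balls $B(x,r)$. Let $h(r)=r^4\log\log(1/r)$ for small $r$, and
let $m^h$ be the Hausdorff measure defined through the sums
$\sum_ih(\diam U_i)$ over covers by arbitrary sets $U_i$. Le Gall
\cite[Theorem 1]{LGH} proved that a.s.\ $m^h=\kappa\,\Vol$ for some constant
$\kappa\in(0,\infty)$, and remarked that computing $\kappa$ ``seems hopeless''.

\begin{theorem}\label{haus}
Almost surely, for every Borel subset $A$ of $\bm_\infty$,
$$m^h(A)=16\,\theta_*\Vol(A)=\frac{3\,\Gamma(1/4)^8}{32\,\pi^2}\,\Vol(A).$$
Moreover, a.s., for $\Vol$-almost every $x$, we have
$\limsup_{r\to0}\Vol(B(x,r))/h(r)=1/\theta_*$.
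\end{theorem}

The proof takes Le Gall's theorem as an input. Estimates for balls give the
inequality $\kappa\le16\theta_*$. For the reverse inequality, one must show that
sets of diameter $2r$ cannot carry a large volume more easily than balls of
radius $r$. We do this in two steps. By a covering theorem for planar graphs
\cite{Bou}, which extends \cite{CEV}, such a set is contained in a bounded number
of balls of radius $r$. We then prove that a union of $k$ such balls still has
exponential moments up to $\theta_*$, whatever the value of $k$. This second step
uses Miermont's bijection with several sources \cite{Mie} and the decomposition
of maps into schemes \cite{CMS,Mie}. The computations in the Brownian plane
follow the method of \cite{CL}, which builds on \cite{Del,Dyn}. Elliptic
functions also appear, for a related equation, in \cite{BDG2}.

Section 2 collects the known results that we need. Theorems \ref{joint},
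\ref{explicit} and \ref{tail} are proved in Section 3. Section 4 contains the
estimate for unions of balls, and Section 5 the proof of Theorem \ref{haus}.

\section{Preliminaries}

\subsection{The Brownian snake}\label{snake}

We use the normalizations of \cite[Section 2.2]{CL}. Let $\N_x$ be the excursion
measure of the Brownian snake $(W_s)_{0\le s\le\sigma}$ started from $x$. We write
$\wh W_s$ for the endpoint of the path $W_s$, $\underline W_s$ for its minimum,
and $W_*=\min_s\wh W_s$. For $a<x$, let $\z_a$ be the total mass of the exit
measure from $(a,\infty)$. Then $\{\z_a>0\}=\{W_*\le a\}$ a.e.,
$\N_x(1-e^{-\nu\sigma})=\sqrt{\nu/2}$, and
\begin{equation}\label{exit}
\N_x(W_*\le a)=\frac3{2(x-a)^2},\qquad
\N_x(1-e^{-\lambda\z_a})=\frac32\Big(x-a+\sqrt{\frac3{2\lambda}}\Big)^{-2}.
\end{equation}
The second formula, expanded at $\lambda=0$, gives $\N_x(\z_a^2)=\infty$.
The special Markov property states that, given the paths stopped at level $a$,
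their continuations form a Poisson measure with intensity $\z_a\N_a$.

If $f\ge0$ is a step function and $c\ge0$, then by Dynkin's results
(\cite{Dyn}; see also \cite[Lemma 4.5]{CL}) the function
\begin{equation}\label{dynkin}
u(x)=\N_x\Big(1-\exp\Big(-c\z_a-\int_0^\sigma f(\wh W_s)
\one_{\{\underline W_s>a\}}\,\rd s\Big)\Big)
\end{equation}
is a bounded $C^1$ solution of $u''=4u^2-2f$ on $(a,\infty)$ with $u(a)=c$.
The difference of two nonnegative solutions is convex where it is positive.
Hence nonnegative solutions that are bounded near $\infty$ are ordered as their
values at $a$. So \eqref{dynkin} is the only such solution with $u(a)=c$. Letting
$c\to\infty$, we see that
$\N_x(1-\one_{\{W_*>a\}}\exp(-\int_0^\sigma f(\wh W_s)\rd s))$ is the smallest
one with $u(a+)=\infty$.

\subsection{The Brownian plane}\label{plane}

We recall the construction of \cite[Section 3.2]{CL}. Let $R$ be a
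nine-dimensional Bessel process started from $0$, and let $L_r$ be its last
passage time at $r$. Given $R$, let $\sum_i\delta_{(t_i,\omega^i)}$ be Poisson
with intensity $4\,\rd t\,\N_{R_t}(\rd\omega\cap\{W_*>0\})$. The tree of
$\omega^i$ is grafted at the point $t_i$ of a half-line labeled by $R$.
The plane $\pp_\infty$ is a quotient of the resulting labeled tree. Labels are
distances to $\rho_\infty$, and the volume is the sum of the Lebesgue measures on
the intervals $[0,\sigma(\omega^i)]$. A vertex belongs to $B_r^\bullet$ if and
only if the minimal label on its ray to infinity is at most $r$. Finally,
$$Z_r=\sum_{i:\,t_i>L_r}\z_r(\omega^i).$$

The process $R$ reversed at $L_c$ is a Bessel process of dimension $-5$ started
from $c$. In particular, the pieces of $R$ between successive last passage times
are independent. The next lemma is proved as \cite[Lemma 4.2]{CL}.

\begin{lemma}\label{FK}
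Let $0<a<c$, and let $u\ge0$ be bounded and continuous on $[a,\infty)$. Up to a
constant factor, $g''=8ug$ has a unique positive bounded solution on
$[a,\infty)$, and
$$\E\Big[\exp\Big(-4\int_{L_a}^{L_c}\Big(u(R_t)-\frac3{2R_t^2}\Big)\rd t\Big)\Big]
=\frac{c^3g(c)}{a^3g(a)}.$$
\end{lemma}

\begin{proof}
Let $\beta$ be a Brownian motion started from $c$, and let $\tau$ be its hitting
time of $a$. Up to its hitting time of $a$, the law of the reversed process has
density $(c/a)^3\exp(-6\int_0^\tau\beta_t^{-2}\rd t)$ with respect to that of
$\beta$ \cite[Lemma 1]{LGB}. The expectation is therefore
$(c/a)^3\,\E[\exp(-4\int_0^\tau u(\beta_t)\rd t)]$. The Feynman--Kac formula gives
both assertions.
\end{proof}

\subsection{The Brownian sphere}\label{sphere}

The space $\bm_\infty$ is a quotient of $[0,1]$, constructed under
$\N_0(\cdot\mid\sigma=1)$. The measure $\Vol$ is the image of Lebesgue measure
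under the projection $\bp$. If $x_*$ is the point with minimal label, then
$D(x_*,\bp(s))=\wh W_s-W_*$. The space is geodesic, and $\Vol$ has no atoms.
We need the following facts.

\begin{enumerate}
\item[(a)] For each $s\in[0,1]$, the sphere pointed at $\bp(s)$ has the same law
as the sphere pointed at $x_*$. Moreover $\E[\Vol(B(x_*,r))^2]\le Cr^8$ for all
$r>0$ \cite[Propositions 4 and 7]{LGH}.
\item[(b)] Under $\N_0(\cdot\mid W_*=-a)$, the occupation measure of $\wh W-W_*$
is distributed as the sum of the occupation measures of the $\omega^i$ with
$t_i<L_a$ (\cite{LGB}; see \cite[Proposition 5]{LGH}).
\item[(c)] For $q>4$ and every interval $I\subset[0,1]$ of length $|I|$, we have
$\E[(\diam\bp(I))^q]\le C_q|I|^{q/4}$. Indeed, $\diam\bp(I)$ is at most twice the
oscillation of $\wh W$ on $I$, and Kolmogorov's argument applies to the standard
bound $\E[|\wh W_s-\wh W_t|^q]\le C_q|s-t|^{q/4}$.
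\item[(d)] Let $Q_m$ be uniform among rooted planar quadrangulations with $m$
faces, whose number is asymptotic to $2\pi^{-1/2}12^mm^{-5/2}$. Equip its vertex
set with $(9/(8m))^{1/4}$ times the graph distance $d$, and with $1/m$ times the
counting measure. This space converges in law to $\bm_\infty$ in the
Gromov--Hausdorff--Prokhorov sense \cite[Theorem 7]{LGD}.
\end{enumerate}

\section{The volume of balls}

\subsection{The joint law}

\noindent{\it Proof of Theorem \ref{joint}.}
Put $r_{n+1}=\infty$ and $f_{n+1}=0$, and let $f(m,x)=f_j(x)$ when
$r_{j-1}<m\le r_j$. For $1\le j\le n+1$ and $x>r_{j-1}$, set
$$A_j=\sum_{i=1}^{j-1}\lambda_i\z_{r_i}
+\int_0^\sigma f(\underline W_s\wedge r_j,\wh W_s)\,\rd s,\qquad
u_j(x)=\N_x\big(1-\one_{\{W_*>0\}}e^{-A_j}\big).$$
By subsection \ref{snake}, $u_1$ is the function in the statement. For $j\ge2$,
the special Markov property at level $r_{j-1}$ shows that $u_j$ is given by
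\eqref{dynkin} with $a=r_{j-1}$, $f=f_j$ and
$c=u_{j-1}(r_{j-1})+\lambda_{j-1}$. Thus $u_2,\dots,u_n$ are also those of the
statement, and by \eqref{exit},
$$u_{n+1}(x)=\tfrac32(x-r_n+s)^{-2},\qquad\text{where }
s=\Big(\frac3{2(u_n(r_n)+\lambda_n)}\Big)^{1/2}.$$

If $L_{r_{j-1}}<t_i<L_{r_j}$, the minimum of $R$ on $[t_i,\infty)$ lies in
$(r_{j-1},r_j]$. The contribution of $\omega^i$ to $A$ is then $A_j(\omega^i)$.
The exponential formula and the independence of the pieces of $R$ give
$$\E[e^{-A}]=\prod_{j=1}^{n+1}\E\Big[\exp\Big(-4\int_{L_{r_{j-1}}}^{L_{r_j}}
\Big(u_j(R_t)-\frac3{2R_t^2}\Big)\rd t\Big)\Big].$$
The $j$-th factor is the Laplace transform of the contribution of the trees
grafted between $L_{r_{j-1}}$ and $L_{r_j}$. This contribution is finite, so the
factor is positive. We now apply Lemma \ref{FK}.

For $j=1$, let $a\to0$ in the lemma. We find that $a^3g_1(a)$ has a finite
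positive limit, which we may normalize to be $1$, and that the first factor is
$r_1^3g_1(r_1)$. For $2\le j\le n$, the factor is
$r_j^3g_j(r_j)/(r_{j-1}^3g_j(r_{j-1}))$. For $j=n+1$, take
$g(x)=(x-r_n+s)^{-3}$ and let $c\to\infty$, which gives $(s/r_n)^3$. The product
equals $s^3g_n(r_n)$. \hfill$\square$

\subsection{Explicit formulas}

\noindent{\it Proof of Theorem \ref{explicit}.}
Take $n=1$, $r_1=r$ and $f=f_1=\nu+\mu\one_{[0,r]}$. Write $u=u_1$, $p=u(r)$ and
$\Psi(v)=\frac83(v-a)^2(v+2a)$. Since $f$ is nonincreasing, translation
invariance of the snake shows that $u$ is nonincreasing. We also have
$u>\N_0(1-e^{-\nu\sigma})=a$. On $(r,\infty)$, the equation
$u''=4(u^2-a^2)$ forces $u\to a$ and $u'\to0$ at infinity. Integrating once, we get
$$(u')^2=\Psi(u)\ \text{ on }[r,\infty),\qquad
(u')^2=\Psi(u)-4\mu(u-p)\ \text{ on }(0,r].$$
If $u'$ vanished at a point of $(0,r)$, then so would $u''$ by monotonicity, and
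$u$ would be constant on $(0,r)$, which is impossible. Therefore
\begin{equation}\label{quad}
r-x=\int_0^{u(x)-p}\frac{\rd y}{\sqrt{\Psi(p+y)-4\mu y}},\qquad 0<x\le r.
\end{equation}
Letting $x\to0$ gives $J(p)=r$. Since $\Psi$ is increasing on $[a,\infty)$, the
domain of $J$ is an open half-line on which $J'<0$. Hence $p$ is unique.

Now regard $p$ as a parameter. Let $u(x;p)$ solve $u''=4u^2-2f$ with $u(r)=p$
and $u'(r)=-\sqrt{\Psi(p)}$, and let $\wt g=\partial_pu$, evaluated at the value
of $p$ found above. Then $\wt g$ is a $C^1$ solution of $\wt g''=8u\wt g$ with
$\wt g(r)=1$. On $[r,\infty)$ it equals $\sqrt{\Psi(u)/\Psi(p)}$, so it is bounded
there. Differentiating \eqref{quad} with respect to $p$ gives
$$\frac{\wt g(x)-1}{|u'(x)|}\longrightarrow|J'(p)|\qquad\text{as }x\to0.$$
By \eqref{quad}, $u(x)\sim3/(2x^2)$ as $x\to0$, and so $|u'(x)|\sim3/x^3$. Thus
$g_1=\wt g/(3|J'(p)|)$, and Theorem \ref{joint} gives
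\begin{equation}\label{triple}
\E\big[e^{-\lambda Z_r-\mu|B_r|-\nu|B_r^\bullet|}\big]
=\frac1{3|J'(p)|}\Big(\frac3{2(p+\lambda)}\Big)^{3/2},\qquad\lambda\ge0.
\end{equation}
By the Gamma law of $Z_r$, the right-hand side is the expectation of
$e^{-\lambda Z_r}$ times the expression in the theorem evaluated at $\ell=Z_r$.
We conclude by injectivity of the Laplace transform. \hfill$\square$

\medskip
\noindent{\it Proof of Corollary \ref{hyper}.}
Take $\nu=0$, and write $p=3/(2s^2)$ and $t=8\mu s^4/81$. The radicand is positive
exactly when $t<1$. The substitution $y=pw$ and the binomial series give
$$J(p)=\frac s2\int_0^\infty\frac{\rd w}{\sqrt{(1+w)^3-\frac{27}4tw}}
=\frac s2\sum_{n\ge0}\frac{(1/2)_n}{n!}\Big(\frac{27t}4\Big)^n
\mathrm B\big(n+1,2n+\tfrac12\big)=sF(t),$$
where $\mathrm B$ is the Beta function. We used
$(\frac12)_{2n}=4^n(\frac14)_n(\frac34)_n$ and
$(\frac32)_{3n}=27^n(\frac12)_n(\frac56)_n(\frac76)_n$. The equation $J(p)=r$
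becomes $\frac{81}8tF(t)^4=\mu r^4$. Differentiation in $s$ gives
$3|J'(p)|=s^3(F+4tF')$, and the first assertion follows from \eqref{triple}.
For the moments, put $z=tF(t)^4$, so that $\rd z=F^3(F+4tF')\,\rd t$. Changing
variables in Cauchy's formula, we get $[z^n](F+4tF')^{-1}=[t^n]F^{-4n-1}$.
\hfill$\square$

\subsection{The upper tail}\label{uppertail}

Take $r=1$ and $\nu=0$, and write
$$J(p,\mu)=\int_0^\infty\big(\tfrac83(p+y)^3-4\mu y\big)^{-1/2}\,\rd y.$$
For $\mu=-\theta<0$, this is defined and continuous for all $p\ge0$, and it
decreases to $0$ as $p\to\infty$. The substitution $y=\sqrt{3\theta/2}\,w$ gives
\begin{equation}\label{critical}
J(0,-\theta)=\frac12\sqrt{\frac38}\,\Big(\frac{3\theta}2\Big)^{-1/4}
\mathrm B\big(\tfrac14,\tfrac14\big)=\Big(\frac{\theta_*}\theta\Big)^{1/4}.
\end{equation}
For $\theta$ near $\theta_*$, the integrands of $\partial_pJ$ and $\partial_\mu J$
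are dominated by multiples of $(y^3+y)^{-5/6}$ and $y(y^3+y)^{-3/2}$. So these
derivatives are continuous at $(0,-\theta_*)$. The same substitution, together with
$\mathrm B(\frac14,\frac14)\mathrm B(\frac34,\frac34)=4\pi$, gives
\begin{equation}\label{derivs}
\partial_pJ(0,-\theta_*)=-2\Big(\frac38\Big)^{3/2}
\Big(\frac{3\theta_*}2\Big)^{-3/4}\mathrm B\big(\tfrac34,\tfrac34\big)
=-\frac{3\pi}{8\theta_*},\qquad
\partial_\mu J(0,-\theta_*)=\frac1{4\theta_*}.
\end{equation}

Let $V=\int_0^\sigma\one_{\{\wh W_s\le1\}}\rd s$, and let $\mathbf n$ be the law of
$V$ under $\N_1(\cdot\cap\{W_*>0\})$, which is an infinite measure on $(0,\infty)$.
Let $Y$ be the contribution to $|B_1|$ of the trees grafted before $L_1$. For real
$\mu$, set
$$p(\mu)=\frac32+\int(1-e^{-\mu v})\,\mathbf n(\rd v),\qquad g(\mu)=\E[e^{-\mu Y}].$$
For $\mu\ge0$, these are $u_1(1)$ and $g_1(1)$, so that
\begin{equation}\label{pg}
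J(p(\mu),\mu)=1,\qquad g(\mu)=\frac1{3|\partial_pJ(p(\mu),\mu)|}.
\end{equation}
By \eqref{critical} and the implicit function theorem, the equation $J(p,\mu)=1$
defines a positive analytic function of $\mu\in(-\theta_*,\infty)$, which tends
to $0$ at $-\theta_*$. Both $g$ and $e^{-p}$ are Laplace transforms of positive
measures, and such a transform is singular at its abscissa of convergence.
Hence \eqref{pg} holds for all $\mu>-\theta_*$. Monotone convergence and
\eqref{derivs} then give
\begin{equation}\label{endpoint}
p(-\theta_*)=0,\qquad\int ve^{\theta_*v}\,\mathbf n(\rd v)=\frac2{3\pi},\qquad
g(-\theta_*)=\frac{8\theta_*}{9\pi}.
\end{equation}

\noindent{\it Proof of Theorem \ref{tail}.}
By Theorem \ref{explicit}, given $Z_1=\ell$, the volume $|B_1|$ is distributed as
$Y+S_\ell$, where $S$ is an independent driftless subordinator with L\'evy measure
$\mathbf n$. Let $\wt S$ be the driftless subordinator with L\'evy measure
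$e^{\theta_*v}\mathbf n(\rd v)$. Let $\wt Y$ be independent of $\wt S$, with law
$e^{\theta_*y}\P(Y\in\rd y)/g(-\theta_*)$. Since $p(-\theta_*)=0$, we have
$$\P(\wt S_\ell\in\rd v)=e^{\theta_*v-3\ell/2}\,\P(S_\ell\in\rd v).$$
The density of $Z_1$ is $\sqrt{27/(2\pi)}\,\ell^{1/2}e^{-3\ell/2}$. With
$X_\ell=\wt Y+\wt S_\ell$ and $\psi(x)=e^{-\theta_*x}\one_{\{x>0\}}$, it follows that
\begin{equation}\label{tilt}
e^{\theta_*v}\,\P(|B_1|>v)=\sqrt{\frac{27}{2\pi}}\;\frac{8\theta_*}{9\pi}\;
\E\Big[\int_0^\infty\ell^{1/2}\,\psi(X_\ell-v)\,\rd\ell\Big].
\end{equation}
The subordinator $\wt S$ is nonlattice with mean $2/(3\pi)$. By the renewal
theorems, $\E[\int_0^\infty\psi(X_\ell-v)\rd\ell]\to3\pi/(2\theta_*)$, and the first
passage time $\tau_v$ of $X$ above $v$ satisfies $\tau_v/v\to3\pi/2$ in $L^1$.
The integrand in \eqref{tilt} vanishes before $\tau_v$. By the strong Markov
property, the conditional mean of $\psi(X_{\tau_v+s}-v)$ given the past at time
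$\tau_v$ is at most $\E[e^{-\theta_*\wt S_s}]=e^{-3s/2}$. Hence
$$\E\Big[\int_0^\infty\Big|\sqrt{\tfrac\ell v}-\sqrt{\tfrac{3\pi}2}\Big|\,
\psi(X_\ell-v)\,\rd\ell\Big]\le\int_0^\infty
\Big(\E\Big|\sqrt{\tfrac{\tau_v}v}-\sqrt{\tfrac{3\pi}2}\Big|+\sqrt{\tfrac sv}\Big)
e^{-3s/2}\,\rd s\longrightarrow0.$$
So the expectation in \eqref{tilt} is asymptotic to
$(3\pi/2)^{3/2}\sqrt v/\theta_*$, and the constants multiply to $6$.
\hfill$\square$

\subsection{Large volumes at small scales}

As in \cite{LGH}, we use independent pieces of the spine to find balls of large
volume. The identity $p(-\theta_*)=0$ provides the sharp constant.

\begin{proposition}\label{lower}
Almost surely, $\limsup_{r\to0}\Vol(B(x,r))/h(r)\ge1/\theta_*$ for $\Vol$-almost
every $x\in\bm_\infty$.
\end{proposition}

\begin{proof}
Let $\theta>\theta_*$. By \eqref{endpoint}, $p(-\theta)\in[-\infty,0)$. For $x>1$,
the special Markov property at level $1$ gives
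$$\N_x\big((e^{\theta V}-1)\one_{\{W_*>0\}}\big)
=\N_x\big(\one_{\{\z_1>0\}}(e^{-p(-\theta)\z_1}-e^{-3\z_1/2})\big)=\infty,$$
because $\N_x(\z_1^2)=\infty$. Let $2^{-4j}X_j$ be the volume of the vertices with
label at most $2^{-j}$ in the trees grafted between $L_{2^{-j}}$ and $L_{2^{1-j}}$.
By scaling and subsection \ref{plane}, the $X_j$ are i.i.d. The last display and
the exponential formula give $\E[e^{\theta X_0}]=\infty$, that is,
$\sum_j\P(\theta X_j>\log j)=\infty$. Thus $\limsup X_j/\log j\ge1/\theta_*$ a.s.
By fact (b), $\N_0$-a.e.,
$$\limsup_{r\to0}\frac1{h(r)}\int_0^\sigma\one_{\{\wh W_s-W_*\le r\}}\,\rd s
\ge\frac1{\theta_*}.$$
This property is scale invariant, so it also holds given $\sigma=1$. This proves
the assertion at $x_*$, and fact (a) completes the proof.
\end{proof}

\section{Unions of balls}

We now show that a union of $k$ balls of radius $r$ has exponential moments up to
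$\theta_*r^{-4}$. We first work with discrete objects. In the next two
subsections, we fix $\theta\in(0,\theta_*)$ and integers $K\ge1$ and $k\ge2$. The
integer $n$ is large, and the positive constants $c,C$ depend only on
$\theta,K,k$. A labeling of a planar map assigns positive integers $\ell(v)$ to
its vertices, in such a way that the labels of neighbors differ by at most $1$.
Labels not exceeding $Kn$ are called \emph{low}. Set
$$\wt\theta=\tfrac89\theta,\qquad
\xi_x=\exp\big(\wt\theta n^{-4}\one_{\{x\le n\}}\big),\qquad I=\{1,\dots,(K+1)n\}.$$

\subsection{Labeled trees and paths}

Let $T_x$ be the total weight of labeled plane trees with root label $x$, when
each vertex $v$ other than the root has weight $\xi_{\ell(v)}/12$. Then $T$ is the
smallest solution of
\begin{equation}\label{trees}
T_x=\Big(1-\frac1{12}\sum_{y\ge1,\,|y-x|\le1}\xi_yT_y\Big)^{-1},\qquad x\ge1.
\end{equation}
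When $\xi\equiv1$, the total weight is $2(1-\alpha(x))$, where
$\alpha(x)=2/((x+1)(x+2))$ \cite{BDG}. Let $T'$ be defined as $T$, with $\xi$
replaced by $\xi'=\xi+\gamma n^{-4}\one_I$. We write
$Pf(x)=\frac13(f(x-1)+f(x)+f(x+1))$.

\begin{lemma}\label{super}
There are constants $\gamma>0$ and $A\ge1$ such that, for large $n$ and all $x\ge1$,
$$1\le2(1-\alpha(x))\le T_x\le T'_x\le2(1-\alpha(x+An)).$$
\end{lemma}

\begin{proof}
Only the last inequality needs a proof. Let $v$ be the $C^1$ function that
vanishes on $[K+2,\infty)$ and solves
$$\tfrac13v''=v^2+\wt\theta\,\one_{[0,1+\gamma]}+3\gamma\qquad\text{on }[0,K+2].$$
If $\gamma=0$, then $v=0$ on $[1,\infty)$. To the left of $1$, the function
$u=\frac34v$ satisfies $(u')^2=\frac83u^3+4\theta u$, so it blows up at distance
$J(0,-\theta)$ from $1$. This distance exceeds $1$ by \eqref{critical}. By
continuous dependence on the parameter, we can fix $\gamma>0$ such that $v$ is
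finite on $[0,\infty)$. Note that $v\ge0$. Choose an integer $A$ with
$4\sup v\le\gamma A^2$, and set, for $x\ge0$,
$$a_x=\alpha(x+An),\qquad V_x=n^{-2}v(x/n),\qquad U=a+V.$$
Then $0\le U\le Cn^{-2}$. With $\xi'_0=1$, we claim that on $\{x\ge1\}$,
\begin{equation}\label{subsol}
PU-U\ge\frac{U^2}{1-U}+P(\xi'-1).
\end{equation}
A direct computation gives $Pa-a=a^2/(1-a)$. So we have to check that
\begin{equation}\label{subsol2}
PV-V\ge\frac{U^2}{1-U}-\frac{a^2}{1-a}+P(\xi'-1).
\end{equation}
For $x\ge(K+2)n$, the right-hand side is $0$ and the left-hand side is
nonnegative. Uniformly in $1\le x<(K+2)n$, we have
$$n^4(PV-V)_x=\frac13\int_{-1}^1(1-|s|)\,v''\Big(\frac{x+s}n\Big)\rd s
\ge v(x/n)^2+\wt\theta\,\one_{\{x\le n+1\}}+3\gamma-o(1).$$
Since $n^2a_x\le2/A^2$, the right-hand side of \eqref{subsol2} multiplied by $n^4$
is at most $v(x/n)^2+\wt\theta\,\one_{\{x\le n+1\}}+2\gamma+o(1)$. This proves
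\eqref{subsol}.

Set $\wh T=2(1-U)$. By \eqref{subsol},
$$1-\tfrac14P(\xi'\wh T)\ge\tfrac12\big(1+PU-P(\xi'-1)\big)\ge1/\wh T.$$
So $\wh T$ is a supersolution of \eqref{trees} for the weights $\xi'$. Induction on
the height of the trees gives $T'\le\wh T\le2(1-a)$.
\end{proof}

We next consider paths carrying trees on both sides. For $x,y\ge1$, let
$$H(x,y)=\tfrac1{12}\,\xi_yT_y^2\,\one_{\{|x-y|\le1\}},\qquad G=\sum_{i\ge0}H^i.$$
Thus $G(x,y)$ is the total $H$-weight of paths from $x$ to $y$. Let $G^*(x,y)$ be
the same sum restricted to paths that visit a low label. By Lemma \ref{super},
$1\le\xi T^2\le5$. In particular, $G(x,y)\le5\,G(y,x)$.

\begin{lemma}\label{green}
There is a function $w$ with $0\le w\le2n^2$ and $w(N)\le Cn^3N^{-3}$ for
$N\ge n$, such that
$$G(w^2)\le Cn^2w,\qquad G^*(x,y)\le Cn\,w(x)\,w(y).$$
\end{lemma}

\begin{proof}
Set $\varphi=1/T-1/T'\in[0,1]$ and $w=n^2\varphi+\one_I$. By Lemma \ref{super},
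$\varphi_N\le T'_N-T_N\le CnN^{-3}$, which gives the bounds on $w$. We have
$T'=T/(1-T\varphi)\ge T+T^2(\varphi+\varphi^2)$. Hence \eqref{trees} gives
\begin{equation}\label{harm}
\varphi_x=\frac1{12}\sum_{y\ge1,\,|y-x|\le1}(\xi'_yT'_y-\xi_yT_y)
\ge H\big(\varphi+\varphi^2+cn^{-4}\one_I\big)(x).
\end{equation}
By iteration,
\begin{equation}\label{iter}
\sum_{i\ge1}H^i\big(\varphi^2+cn^{-4}\one_I\big)\le\varphi.
\end{equation}
Since $w^2\le2n^4\varphi^2+2\cdot\one_I$ and $w^2\le2n^2w$, it follows that
$G(w^2)\le Cn^2w$. In particular, $G\one_I\le Cn^2w$.

Let $j$ be a low label, and let $\tau(x)=(1-|x-j|/n)_+^2$. We have
$P\tau-\tau\le n^{-2}$ away from $j$, and
$(P\tau-\tau)(j)=-\frac4{3n}+\frac2{3n^2}$. Also $H\le(1+Cn^{-4})P$, because
$T\le2$. Therefore
$$\tau-H\tau\ge n^{-1}\one_{\{j\}}-Cn^{-2}\one_I.$$
Applying $G$ and using $\tau\le\one_I\le w$, we get
\begin{equation}\label{point}
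G(x,j)\le Cn\,w(x),\qquad G(j,x)\le Cn\,w(x).
\end{equation}
If $x$ is low, then $w(x)\ge1$, and the bound on $G^*(x,y)$ follows.

Suppose that $x>Kn$. Then $G^*(x,y)=H^*(x)\,G(Kn,y)$, where $H^*(x)$ is the weight
of paths from $x$ stopped at their first visit to $Kn$. Since
$\varphi\ge H\varphi$, we have $\varphi_x\ge H^*(x)\varphi_{Kn}$. On labels larger
than $n/2$, Lemma \ref{super} gives $H\ge(1-Cn^{-2})P$. The random walk with kernel
$P$ stays at distance less than $n/2$ from its starting point during $n^2$ steps
with probability at least $c$. So \eqref{iter} yields $\varphi_{Kn}\ge cn^{-2}$.
Hence $H^*\le Cw$, and we conclude with \eqref{point}.
\end{proof}

\subsection{Labeled maps}

Give a labeled planar map $\mathfrak m$ the weight
$12^{-\#\text{edges}}\prod_v\xi_{\ell(v)}$. Call $\mathfrak m$ \emph{linked} if its
dual graph remains connected when we keep only the duals of those edges that
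have an endpoint with a low label.

\begin{proposition}\label{count}
For large $n$ and every $N\ge n$, the total weight of linked rooted labeled planar
maps with $k$ faces and root label $N$ is at most $Cn^{5k-4}N^{-3}$.
\end{proposition}

\begin{proof}
Repeatedly erase the vertices of degree one other than the root vertex. In the
remaining map, call \emph{nodes} the root vertex and the vertices of degree at
least three. The nodes are joined by chains of edges. Replacing each chain by a
single edge gives the scheme of $\mathfrak m$. By Euler's formula, there are
finitely many schemes with $k$ faces.

The map is recovered from its scheme, the labeled chains, and the trees grafted
in the corners, the root corner receiving two trees. Sum over these trees. Each
node then contributes a factor at most $C$. A chain with labels $x_0,\dots,x_i$,
read in either direction, contributes
$$12^{-i}\prod_{0<j<i}\xi_{x_j}T_{x_j}^2\le\prod_{0<j\le i}H(x_{j-1},x_j).$$

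If $\mathfrak m$ is linked, its dual has a spanning tree made of the duals of $k-1$
edges with a low endpoint. These edges are not bridges, so they belong to chains.
The chains are distinct, because all edges of a chain separate the same two faces.
By planar duality, the other chains form a spanning tree $\mathfrak t$ of the
scheme. There are finitely many choices for the scheme and for $\mathfrak t$, and
we fix one.

Bound the weight of each edge of $\mathfrak t$ by $G$, directed away from the root.
Bound the weight of each of the other $k-1$ edges by
$G^*(x,y)\le Cn\,w(x)w(y)$. This produces a factor $Cn^{k-1}$, and a factor
$w^{a_z}$ at each node $z$, where $a_z$ is the number of half-edges at $z$ that are
not in $\mathfrak t$. Let $b_z$ be $a_z$ plus the number of children of $z$ in
$\mathfrak t$. Then $b_z\ge2$ if $z$ is not the root, and $b_z\ge1$ at the root.
Let $p_z$ be the sum of the $a_{z'}$ over the descendants $z'$ of $z$, including
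$z$ itself. Let $W_z$ be the weight of the subtree of $\mathfrak t$ above $z$, summed
over all labels except that of $z$. We claim that
$$W_z\le Cn^{2(p_z-b_z)}\,w^{b_z}.$$
This is clear for a leaf. If it holds for a node $z$ other than the root, then
$w\le2n^2$ and Lemma \ref{green} give
$GW_z\le Cn^{2(p_z-2)}G(w^2)\le Cn^{2(p_z-1)}w$. Multiplying these bounds over the
children of a node proves the claim by induction.

At the root, $p_z=2k-2$, and so $W_z(N)\le Cn^{4k-6}w(N)$. The total weight is thus
at most $Cn^{5k-7}w(N)\le Cn^{5k-4}N^{-3}$.
\end{proof}

\subsection{The scaling limit}\label{limit}

It is convenient to randomize the total volume. Let $\chi$ be uniform on $[1,2]$ and
independent of $\bm_\infty$, and let $S$ be the space
$(\bm_\infty,\chi^{1/4}D,\chi\Vol)$. In this subsection and the next one, $D$ and
$\Vol$ refer to $S$, and $B^\circ(x,r)$ denotes an open ball. By fact (d), if
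$m=\lfloor\frac98\chi M^4\rfloor$, then $Q_m$ with the distance $d/M$ and mass
$8/(9M^4)$ per vertex converges in law to $S$ as $M\to\infty$. For $b>0$, let
$\Omega_b$ be the event that all closed balls of radius $2b$ in $S$ have volume at
most $1/2$. Then $\P(\Omega_b)\to1$ as $b\to0$.

\begin{proposition}\label{union}
Fix $\theta\in(0,\theta_*)$, $\delta\in(0,1)$, $b>0$, and integers $K\ge1$ and
$k\ge2$. Set
$$\Phi_{k,r}(x_1,\dots,x_k)=\one_{\{\delta r<D(x_i,x_j)<Kr,\ \forall i\ne j\}}
\exp\Big(\theta r^{-4}\,\Vol\Big(\bigcup_{i=1}^kB^\circ(x_i,r)\Big)\Big).$$
There is a constant $C$ such that, for every $r<b/(3K)$,
$$\E\Big[\one_{\Omega_b}\int\Phi_{k,r}\,\rd\Vol^{\otimes k}\Big]\le Cr^{4(k-1)}.$$
\end{proposition}

\begin{proof}
Let $\mathcal I$ be the integral of
$\Phi_{k,r}(x_1,\dots,x_k)\one_{\{D(x_0,x_i)>b,\ \forall i\ge1\}}$ over
$(x_0,\dots,x_k)\in S^{k+1}$. On $\Omega_b$, we have
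$\mathcal I\ge\frac12\int\Phi_{k,r}\,\rd\Vol^{\otimes k}$, so it is enough to bound
$\E[\mathcal I]$. Let $\mathcal I_M(Q_m)$ be the same functional of the rescaled
quadrangulation.

The functional $\mathcal I$ is lower semicontinuous for
Gromov--Hausdorff--Prokhorov convergence. Indeed, embed the spaces in a common
compact space in which the measures converge weakly. All inequalities in the
integrand are strict and the balls are open, so the lower limit of the integrands
along convergent tuples is at least the limiting integrand. Fatou's lemma gives
the semicontinuity, and then
\begin{equation}\label{fatou}
\E[\mathcal I]\le\liminf_{M\to\infty}M^{-4}\sum_m\E[\mathcal I_M(Q_m)],
\end{equation}
where the sum is over $\frac98M^4-1\le m\le\frac94M^4$.

We recall Miermont's bijection \cite[Theorem 4]{Mie}. Let $q$ be an unrooted planar
quadrangulation with $m$ faces and distinguished vertices $v_1,\dots,v_k$. Let
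$d_1,\dots,d_k\ge0$ be integers, called delays, such that for $i\ne j$,
$$|d_i-d_j|<d(v_i,v_j),\qquad d_i-d_j+d(v_i,v_j)\text{ is even}.$$
These data are encoded injectively by a planar map $\mathfrak m$ with $m$ edges and
$k$ numbered faces. Its vertices are those of $q$ other than $v_1,\dots,v_k$, and
they are labeled by $\ell(v)=\min_i(d(v,v_i)+d_i)$. The vertex $v_i$ lies in the
$i$-th face. Each edge of $q$ is drawn inside a single face, and joins a corner of
that face to another one or to the corresponding $v_i$.

Choose $\ve\in(0,\delta)$ and $\theta_1$ with
$\theta(1+\ve)^4<\theta_1<\theta_*$, and put $n=\lceil(1+\ve)rM\rceil$. Let $M$ be
large, and let $(v_0,\dots,v_k)$ be a tuple that contributes to $\mathcal I_M(q)$.
Since $q$ is bipartite, all delays in $[0,\ve rM]$ with
$d_i\equiv d(v_1,v_i)\pmod2$ are admissible. There are at least $cn^k$ such choices,
and each of them has the following three properties.

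\begin{enumerate}
\item[(i)] All vertices of $\mathfrak m$ at distance less than $rM$ from some $v_i$
have label at most $n$. So the exponential factor in $\Phi_{k,r}$ is at most
$C\prod_v\xi_{\ell(v)}$, where $\xi$ is defined with the parameter $\theta_1$.
\item[(ii)] The vertex $v_0$ has label $N>bM\ge n$.
\item[(iii)] The map $\mathfrak m$ is linked. Indeed, along a geodesic of $q$ from
$v_1$ to $v_i$, we have $\ell\le(K+\ve)rM\le Kn$. This geodesic starts in the first
face and ends in the $i$-th face. It can change face only at a vertex of
$\mathfrak m$, and the edges around this vertex link the two faces.
\end{enumerate}

Root $\mathfrak m$ at a corner of $v_0$. Each isomorphism class of marked
quadrangulations has at most $4m$ rooted versions, and the faces of $\mathfrak m$
can be numbered in $k!$ ways. Proposition \ref{count} and the enumeration formula
in fact (d) now give
$$n^k\,M^{4(k+1)}\sum_m\frac{m^{-5/2}}{4m}\,\E[\mathcal I_M(Q_m)]
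\le C\sum_{N>bM}n^{5k-4}N^{-3}\le Cn^{5k-4}M^{-2}.$$
Since $m$ is of order $M^4$, this implies
$M^{-4}\sum_m\E[\mathcal I_M(Q_m)]\le C(n/M)^{4k-4}$. The constants do not depend
on $r$, and the result follows from \eqref{fatou}.
\end{proof}

\section{The Hausdorff measure of the Brownian sphere}

\subsection{Sets of given diameter}

We use the main theorem of \cite{Bou}, in the case of planar graphs: there is an
absolute constant $k_0$ such that, for any family of pairwise intersecting balls
in a finite planar graph, some set of at most $k_0$ vertices meets every ball of
the family.

\begin{lemma}\label{cover}
Almost surely, for every $r>0$, every subset of $S$ with diameter at most $2r$ is
covered by $k_0$ closed balls of radius $r$.
\end{lemma}

\begin{proof}
By Skorokhod's theorem, we may assume that $S$ and the rescaled quadrangulations
are embedded in one compact space, at Hausdorff distance $\delta_M\to0$. Let
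$A\subset S$ have diameter at most $2r$, and let $A_M$ be the set of vertices within
distance $\delta_M$ of $A$. The graph balls of radius $\lceil M(r+\delta_M)\rceil$
centered in $A_M$ intersect pairwise, so they are all met by a set of $k_0$ vertices.
Along a subsequence, these vertices converge to points of $S$. Every point of $A$
is within distance $r$ of one of the limits.
\end{proof}

\begin{proposition}\label{upper}
Let $t>1/(16\theta_*)$. Almost surely, for $\Vol$-almost every $x\in S$, all closed
sets $A\ni x$ of sufficiently small diameter satisfy $\Vol(A)\le t\,h(\diam A)$.
\end{proposition}

\begin{proof}
Choose $\ve\in(0,1/4)$, $\theta<\theta_*$ and $\eta>0$ such that
$$\beta:=\frac{16\,t\,\theta}{(1+\ve)^4(1+2\ve)^4}>1+(k_0+1)\eta.$$
Let $r_j=(1+\ve)^{-j}$. Let $E_j$ be the union of all closed sets $A$ with
$2r_{j+1}<\diam A\le2r_j$ and $\Vol(A)>t\,h(\diam A)$. It suffices to prove that
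$\sum_j\Vol(E_j)<\infty$ a.s., where $\Vol$ is understood as an outer measure. We
fix a large $j$ and write $r=r_j$.

\smallskip
\noindent{\bf Removing points near balls of small volume.}
Divide $[0,1]$ into intervals of equal length
$\ell=1/\lceil j^\eta r^{-4}\rceil$. Call such an interval $I$ \emph{bad} if
$\diam\bp(I)\ge\ve r/4$. Let $F_j$ be the set of points within distance $3r$ of the
image of a bad interval. If
$2^i\ve r/4\le\diam\bp(I)<2^{i+1}\ve r/4$ for some $i\ge0$, then the contribution of
$I$ to $F_j$ lies in the ball of radius $2^{i+2}r$ centered at the image of the left
endpoint of $I$. Facts (a) and (c) and the Cauchy--Schwarz inequality give, for
$q>8$,
$$\E[\Vol(F_j)]\le\frac C\ell\sum_{i\ge0}
\Big(\frac\ell{(2^ir)^4}\Big)^{q/8}(2^ir)^4
\le C\Big(\frac{r^4}\ell\Big)^{1-q/8}.$$
For large $q$, this is at most $Cj^{-2}$. So $\sum_j\Vol(F_j)<\infty$ a.s. If
$x\notin F_j$ and $D(x,y)\le3r$, then $y$ lies in the image of an interval that is
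not bad, and therefore
\begin{equation}\label{fat}
\Vol(B^\circ(y,\ve r/4))\ge\ell.
\end{equation}

\noindent{\bf Applying the estimate for unions of balls.}
We work on $\Omega_b$ with $r<b/100$, so that $\diam S>6r$. Let
$x\in E_j\setminus F_j$, and let $A\ni x$ be as in the definition of $E_j$. By
Lemma \ref{cover}, $A$ is covered by at most $k_0$ balls of radius $r$ whose centers
are within distance $3r$ of $x$. Add to these centers the point $x$ and a point at
distance exactly $3r$ from $x$. From the resulting set, extract a maximal family
$y_1=x,y_2,\dots,y_k$ with mutual distances at least $\ve r$. Then
$2\le k\le k_0+2$, and $A\subset\bigcup_iB^\circ(y_i,(1+\ve)r)$.

Put $r'=(1+2\ve)r$ and $x_1=x$, and take any $x_i\in B^\circ(y_i,\ve r/4)$ for
$i\ge2$. The mutual distances of the $x_i$ lie in $(\ve r'/4,7r')$, and
$A\subset\bigcup_iB^\circ(x_i,r')$. Moreover,
$$\theta r'^{-4}\,\Vol(A)\ge\theta r'^{-4}\,t\,h(2r_{j+1})\ge\beta\log j-C.$$
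Define $\Phi_{k,r'}$ with $\delta=\ve/4$ and $K=7$. By \eqref{fat}, we obtain
$$\int\Phi_{k,r'}(x,x_2,\dots,x_k)\,\Vol(\rd x_2)\cdots\Vol(\rd x_k)
\ge c\,\ell^{k-1}j^\beta.$$
Integrating over $x$, we see that $\Vol(E_j\setminus F_j)$ is at most
$$Cj^{-\beta}\sum_{k=2}^{k_0+2}\ell^{1-k}\int\Phi_{k,r'}\,\rd\Vol^{\otimes k}.$$
By Proposition \ref{union}, the expectation of this quantity on $\Omega_b$ is at most
$$Cj^{-\beta}\sum_{k=2}^{k_0+2}(r^4/\ell)^{k-1}\le Cj^{(k_0+1)\eta-\beta},$$
which is summable in $j$. Letting $b\to0$ completes the proof.
\end{proof}

\subsection{Identification of the constant}

\noindent{\it Proof of Theorem \ref{haus}.}
Since $h(cr)/h(r)\to c^4$ as $r\to0$, Proposition \ref{upper}, applied to all
rational $t>1/(16\theta_*)$, holds for $\bm_\infty$ as well as for $S$. We now work
in $\bm_\infty$. Taking $A=B(x,r)$ and using Proposition \ref{lower} gives the second
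assertion of the theorem. By \cite[Theorem 1]{LGH}, we have $m^h=\kappa\,\Vol$. It
remains to identify $\kappa$, which we do by the usual density arguments
(compare \cite{RT}).

Let $t>1/(16\theta_*)$. Let $G_\delta$ be the set of points $x$ such that
$\Vol(A)\le t\,h(\diam A)$ for all closed sets $A\ni x$ with $\diam A\le\delta$.
Consider a cover of $\bm_\infty$ by sets $U_i$ of diameter at most $\delta$. Applying
this inequality to the closures of those $U_i$ that meet $G_\delta$, we find that
$t\sum_ih(\diam U_i)$ is at least the outer volume of $G_\delta$. The latter tends
to $1$ as $\delta\to0$, by Proposition \ref{upper}. Hence $t\kappa\ge1$, and
$\kappa\ge16\theta_*$.

Now let $0<t<1/(16\theta_*)$. Let $G$ be the set of points $x$ such that
$\Vol(B(x,r))>t\,h(2r)$ for arbitrarily small $r$. By Proposition \ref{lower}, $G$
has full volume, so $m^h(G)=\kappa$. Fix a small $\delta>0$. Vitali's covering lemma
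provides disjoint balls $B(x_i,r_i)$ with $r_i<\delta$ and
$\Vol(B(x_i,r_i))>t\,h(2r_i)$ such that, for every $N$,
$$G\subset\bigcup_{i\le N}B(x_i,r_i)\cup\bigcup_{i>N}B(x_i,5r_i).$$
By disjointness, $\sum_ih(2r_i)\le1/t$. Since $h(10r)\le Ch(2r)$, it follows that
$\sum_{i>N}h(10r_i)\to0$ as $N\to\infty$. Letting $N\to\infty$ and then
$\delta\to0$, we get $\kappa=m^h(G)\le1/t$. Hence $\kappa\le16\theta_*$.
\hfill$\square$

\end{document}
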